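\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theor}{Theorem}
\newcommand{\qed}{{\hfill $\Box$}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\numberwithin{equation}{section}

\begin{document}
\title{The critical number of replicas for\\ the hyperbolic sigma model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The lattice sigma model with values in hyperbolic space $H^n$ can be
continued, as a probability measure, to all real values of the number of
replicas $n$. On the Bethe lattice Gruzberg and Mirlin found an Anderson-type
transition for $0\le n<1$. We prove that on $\Z^d$, $d\ge3$, there is a
transition if and only if $n<1$, and that the localized phase shrinks to
$\beta=0$ as $n\uparrow1$. Localization is obtained from a correlation
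inequality. Order near $n=1$ follows from a Ward identity for blocks of spins
and a comparison of Langevin dynamics. Supersymmetry is not used.
\end{abstract}

\section{Introduction}

In the replica approach to Anderson localization one studies a sigma model
with noncompact symmetry and sends the number of replicas $n$ to zero
\cite{W,SW}. The simplest example is the $O(n,1)$ vector model, whose spins
lie in hyperbolic space $H^n$. It displays a basic difficulty of the method.
For every integer $n\ge1$ the effective action is convex, and in three
dimensions the model is ordered at all temperatures \cite{SZ}. The transition
that the limit $n\to0$ should describe is absent from all the models one
starts with.

Gruzberg and Mirlin \cite{GM} solved the model on the Bethe lattice with $n$
as a continuous parameter. They found a transition for $0\le n<1$, which at
$n=0$ reduces to that of Zirnbauer's supersymmetric model $H^{2|2}$ \cite{Z}.
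Their solution depends on the absence of loops. As far as we know, it has
remained open whether $n=1$ is also the threshold in finite dimension.

On $\Z^d$ the known results below $n=1$ concern the values $n=0,-2,-4,\dots$,
where the model has a supersymmetric formulation \cite{C}. For $n=0$,
Disertori, Spencer and Zirnbauer \cite{DSZ} proved order at low temperature in
$d\ge3$, and Disertori and Spencer \cite{DS} proved localization at high
temperature. This case also describes reinforced random walks \cite{ST}, and
further proofs of localization are in \cite{ACK,CZ}. The case $n=-2$ describes
random forests \cite{BCHS}, whose ordered phase was constructed in \cite{BCH}.
Exponential decay at high temperature for negative even $n$ was recently
obtained in \cite{DDF}.

Here we treat all real $n$. We show that a localized phase exists for every
$n<1$ in every dimension, and that for $d\ge3$ there is also an ordered phase.
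We then show that, for $d\ge3$ and any fixed temperature, the model is ordered
once $n$ is close enough to $1$. So the phase boundary ends at $n=1$,
$\beta=0$.

There are two obstacles. On the localized side, the proof in \cite{DS} rests on
the supersymmetric identity $Z=1$, which is special to $n=0$. We keep their
expansion in self-avoiding paths and replace this identity by Harris'
inequality. On the ordered side, the determinant enters the action with a
nonlocal \emph{concave} term as soon as $n<1$, and there is no large $\beta$
to compensate for it. We use a Ward identity in which all short distance terms
carry a factor $1-n$. It controls only the maximum of the field over a block,
and a dynamical argument takes us from the maximum to a single site.

\subsection{The model}

Let $\Lambda\subset\Z^d$ be finite. We consider fields $t\in\R^\Lambda$, with
the boundary condition $t_j=0$ for $j\notin\Lambda$. We write $|x|$ for the
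$\ell^1$ norm, $i\sim j$ if $|i-j|=1$, and $(ij)$ for unordered nearest
neighbor pairs. For $\beta>0$ set
\begin{equation}
S(t)=\beta\sum_{(ij)}\bigl(\cosh(t_i-t_j)-1\bigr),
\end{equation}
and let $D=D(t)$ be the matrix on $\Lambda$ whose nonzero entries are
\begin{equation}
D_{ii}=\beta\sum_{j\sim i}e^{t_j-t_i},\qquad D_{ij}=-\beta\quad(i\sim j).
\end{equation}
The matrix $A_{ij}=e^{t_i}D_{ij}e^{t_j}$ is the Dirichlet Laplacian with
conductances $c_{ij}=\beta e^{t_i+t_j}$. That is, for $f,f'$ vanishing outside
$\Lambda$,
\begin{equation}
(f,Af')=\cE(f,f'):=\sum_{(ij)}c_{ij}(f_i-f_j)(f'_i-f'_j).
\end{equation}
In particular $D$ is positive definite. The model with $n\in\R$ replicas is
the probability measure
\begin{equation}\label{eq:mu}
d\mu(t)=\frac1Z\,e^{-S(t)}\,[\det D(t)]^{a}\prod_{j\in\Lambda}dt_j,
\qquad a=\frac{1-n}{2}.
\end{equation}
Averages are denoted by $\langle\cdot\rangle$. The density decays doubly
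exponentially, which justifies the integrations by parts below.

\paragraph{Relation with $H^n$.}
For integer $n\ge1$, use horospherical coordinates
$(t,\xi)\in\R\times\R^{n-1}$ on $H^n$. The volume element is
$e^{(n-1)t}dt\,d\xi$, and the hyperbolic cosine of the distance between two
spins is $\cosh(t_i-t_j)+\frac12e^{t_i+t_j}\|\xi_i-\xi_j\|^2$. The integral
over $\xi$ is Gaussian and leaves \eqref{eq:mu}. For $n=0$, \eqref{eq:mu} is
the $t$-marginal of the $H^{2|2}$ model.

\paragraph{The two phases.}
We call $(n,\beta)$ \emph{localized} if there are $p,c,C>0$ such that
$\langle e^{pt_x}\rangle\le Ce^{-c\,{\rm dist}(x,\Lambda^c)}$ for all
$\Lambda$ and $x$. Then $t_x$ drifts linearly to $-\infty$ away from the
boundary. We call $(n,\beta)$ \emph{ordered} if
$\sup_{\Lambda,x}\langle\cosh 2t_x\rangle<\infty$. Then $t_x$ is tight, so the
symmetry $t\to t+{\rm const}$ is spontaneously broken. The two properties
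exclude each other.

\subsection{Main results}

Let $K_\nu(\beta)=\int_0^\infty e^{-\beta\cosh u}\cosh(\nu u)\,du$ be the
modified Bessel function.

\begin{theor}\label{th1}
Let $d\ge1$ and $n<1$. Set $p=\min(a,1)$ and
$\kappa=K_{a-p}(\beta)/K_a(\beta)$. If $(2d-1)\kappa<1$, then for all $\Lambda$
and $x\in\Lambda$
\begin{equation}
\langle e^{pt_x}\rangle\le
\frac{2\,[(2d-1)\kappa]^{{\rm dist}(x,\Lambda^c)}}{1-(2d-1)\kappa}.
\end{equation}
\end{theor}

\paragraph{Remark 1.}
Since $\kappa<1$, the hypothesis always holds for $d=1$. In any dimension it
holds for small $\beta$. Indeed, let $a\le1$ and $L=\ln\beta^{-1}\ge1$. Splitting
the integrals at $u=L$ gives $K_0\le2L$ and $K_a\ge\sinh(aL)/(ea)$, so
\begin{equation}\label{eq:kappa}
\kappa\le 2e\,\frac{aL}{\sinh(aL)}.
\end{equation}
For $a>1$, the recurrence $K_a=K_{a-2}+2(a-1)K_{a-1}/\beta$ gives
$\kappa\le\beta/(|n|-1)$. At $n=0$, $\kappa$ is the integral $I_\beta$ of
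\cite{DS}.

\medskip
For $d\ge3$ let $g_d=(-\Delta)^{-1}_{00}$ be the effective resistance from a
point to infinity in $\Z^d$. Recall that $g_d\le g_3<0.26$.

\begin{theor}\label{th2}
Let $d\ge3$. The following bounds hold for all $\Lambda$ and $x$.
\begin{enumerate}
\item[(i)] If $n<1$ and $\beta>(3-n)g_d$, then
$\langle\cosh2t_x\rangle\le[1-(3-n)g_d/\beta]^{-1}$.
\item[(ii)] If $n\ge1$ and $\beta>0$, then
$\langle\cosh2t_x\rangle\le e^{(n+1)g_d/\beta}$.
\end{enumerate}
\end{theor}

\paragraph{Remark 2.}
Part (ii) is the known convexity argument \cite{SZ}, included for
completeness. Part (i) says nothing about $\beta\le2g_d$, however close $n$ is
to $1$. This is the content of the next result.

\begin{theor}\label{th3}
Let $d\ge3$. There is $C_0=C_0(d)$ such that, if $0<\beta\le1$ and
$1-e^{-C_0/\beta}\le n<1$, then for all $\Lambda$ and $x$
\begin{equation}
\langle\cosh2t_x\rangle\le e^{C_0/\beta}.
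\end{equation}
\end{theor}

\paragraph{Main consequence.}
For $d\ge3$ the model has both a localized and an ordered phase if and only if
$n<1$. Let $\beta_-(n)$ be the largest number such that all
$\beta<\beta_-(n)$ are localized, and $\beta_+(n)$ the smallest such that all
$\beta>\beta_+(n)$ are ordered. For $n<1$ close to $1$,
\begin{equation}\label{eq:line}
\exp\Bigl(-\frac{C}{1-n}\Bigr)\le\beta_-(n)\le\beta_+(n)\le
\frac{C}{|\ln(1-n)|},
\end{equation}
with $C=C(d)$. The lower bound comes from \eqref{eq:kappa}. For the upper
bound use Theorem~\ref{th3} if $\beta\le1$, and Theorem~\ref{th2}(i) with
$3g_d<1$ if $\beta>1$.

We do not prove that $\beta_-=\beta_+$, and we do not determine the true rate
in \eqref{eq:line}. In $d=2$ we obtain only Theorem~\ref{th1}.

\medskip
From now on $c,C$ are positive constants depending only on $d$, and
$X_j=e^{-t_j}$.

\section{Proof of Theorem \ref{th1}}

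We expand $e^{t_x}$ in paths and compare each term with a product of
independent variables.

\paragraph{Step 1.}
Let $\eta_i=\beta\,\#\{j\notin\Lambda:j\sim i\}$. By definition $De^t=\eta$.
The expansion of $D^{-1}$ in self-avoiding paths \cite[Lemma 2]{DS} gives
\begin{equation}
e^{t_x}=(D^{-1}\eta)_x=\sum_\gamma\beta^{|\gamma|}\,
\frac{\det D_{\Lambda\setminus\gamma}}{\det D}.
\end{equation}
Here $\gamma$ runs over self-avoiding paths from $x$, stopped at their first
site outside $\Lambda$, $|\gamma|$ is the number of steps, and
$D_{\Lambda\setminus\gamma}$ is a principal submatrix. Since $p\le1$,
\begin{equation}\label{eq:paths}
\langle e^{pt_x}\rangle\le\sum_\gamma\Bigl\langle\Bigl(\beta^{|\gamma|}\,
\frac{\det D_{\Lambda\setminus\gamma}}{\det D}\Bigr)^p\Bigr\rangle .
\end{equation}

\paragraph{Step 2.}
Fix $\gamma$ and set $m=|\gamma|$, $N=|\Lambda|$. Number the sites of $\Lambda$
from $1$ to $N$, so that the $m$ sites of $\gamma\cap\Lambda$ come last, in the
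order in which they are visited. Define the pivots
\begin{equation}\label{eq:pivots}
y_k=\det D_{\{1,\dots,k\}}\big/\det D_{\{1,\dots,k-1\}}.
\end{equation}
The term of $\gamma$ in \eqref{eq:paths} is the average of
$f(y)=\prod_{k>N-m}(\beta/y_k)^p$.

The law of $y$ is computed in Lemma~\ref{lem:pivots} below. Put $\beta_k=\beta$
for $k>N-m$ and $\beta_k=0$ otherwise. Since $a>0$, there is a product
probability measure $\mu_0$ on $(0,\infty)^N$ with density proportional to
\[
\prod_k y_k^{a-1}\exp\Bigl[-\frac12\Bigl(y_k+\frac{\beta_k^2}{y_k}\Bigr)\Bigr].
\]
By \eqref{eq:law}, the law of $y$ is proportional to $\Psi\,d\mu_0$, where
\begin{equation}
\Psi(y)=\exp\Bigl[-\sum_{k=1}^N\frac1{2y_k}
\Bigl(\sum_{l=k+1}^{N+1}b_{kl}(y)^2-\beta_k^2\Bigr)\Bigr].
\end{equation}

\paragraph{Step 3.}
The functions $b_{kl}$ defined in \eqref{eq:b} are nonnegative and decreasing in each
variable. By our numbering, $b_{k,k+1}\ge\beta$ for $k>N-m$. Hence $\Psi$ is
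increasing and bounded by $1$, while $f$ is decreasing. Under a product
measure an increasing and a decreasing function are negatively correlated
(Harris' inequality \cite{H}). Therefore
\begin{equation}
\langle f\rangle=\frac{\int f\Psi\,d\mu_0}{\int\Psi\,d\mu_0}
\le\int f\,d\mu_0=\kappa^m ,
\end{equation}
where we used
$\int_0^\infty y^{\nu-1}e^{-(y+\beta^2/y)/2}dy=2\beta^\nu K_\nu(\beta)$.
There are at most $2(2d-1)^m$ paths with $m$ steps, and
$m\ge{\rm dist}(x,\Lambda^c)$. Summing over $m$ proves the theorem. \qed

\subsection{The lemmas}

Both lemmas hold for all real $a$. Take any numbering of $\Lambda$, and let
$N+1$ stand for the exterior. Set $W_{kl}=\beta\,{\bf 1}_{k\sim l}$ for
$k<l\le N$ and $W_{k,N+1}=\eta_k$. Define recursively
\begin{equation}\label{eq:b}
b_{kl}(y)=W_{kl}+\sum_{j<k}\frac{b_{jk}(y)\,b_{jl}(y)}{y_j},
\qquad 1\le k<l\le N+1 .
\end{equation}
Thus $b_{kl}$ is a polynomial in $y_1^{-1},\dots,y_{k-1}^{-1}$ with nonnegative
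coefficients. The changes of variables in the next proof were introduced, for
$a=\frac12$, by Sabot, Tarr\`es and Zeng \cite{STZ}.

\begin{lemma}\label{lem:pivots}
The pivots \eqref{eq:pivots} have a density on $(0,\infty)^N$ proportional to
\begin{equation}\label{eq:law}
\prod_{k=1}^Ny_k^{a-1}\exp\Bigl[-\frac12\Bigl(y_k+\frac1{y_k}
\sum_{l=k+1}^{N+1}b_{kl}(y)^2\Bigr)\Bigr].
\end{equation}
Moreover $e^{t_N}=b_{N,N+1}/y_N$.
\end{lemma}

\paragraph{Proof.}
Only the diagonal entries $\lambda_i=D_{ii}$ depend on $t$. Let $\lambda$ be any
diagonal for which the matrix $D$ is positive definite. Then $D^{-1}$ has
positive entries on each connected component of $\Lambda$, and $\eta$ is
nonzero on each component. So $e^t=D^{-1}\eta$ defines the unique $t$ with this
diagonal, and $t\mapsto\lambda$ is a bijection onto $\{D>0\}$. Since
$\partial\lambda_i/\partial t_j=-e^{-t_i}D_{ij}e^{t_j}$, its Jacobian has
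absolute value $\det D$. Also, up to an additive constant,
\[
2S=\sum_i\lambda_i+\sum_i\eta_ie^{t_i}={\rm tr}\,D+(\eta,D^{-1}\eta).
\]
Hence $\lambda$ has density proportional to
$(\det D)^{a-1}e^{-[{\rm tr}D+(\eta,D^{-1}\eta)]/2}$ on $\{D>0\}$.

Now perform Gaussian elimination on $De^t=\eta$. When the first $k-1$ unknowns
have been eliminated, the $k$th equation reads
\[
y_ke^{t_k}-\sum_{k<l\le N}b_{kl}e^{t_l}=b_{k,N+1}.
\]
For $k=N$ this is the last assertion. The same elimination gives
\[
\lambda_k=y_k+\sum_{j<k}\frac{b_{jk}^2}{y_j},\qquad
(\eta,D^{-1}\eta)=\sum_k\frac{b_{k,N+1}^2}{y_k},\qquad \det D=\prod_ky_k .
\]
The map $y\mapsto\lambda$ is triangular with unit Jacobian and takes
$(0,\infty)^N$ onto $\{D>0\}$. This yields \eqref{eq:law}. \qed

\begin{lemma}\label{lem:sym}
For $x\in\Lambda$, the density of $t_x$ is $e^{-at}$ times an even function of
$t$.
\end{lemma}

\paragraph{Proof.}
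Give $x$ the number $N$ and condition on $y_1,\dots,y_{N-1}$. This fixes
$b=b_{N,N+1}>0$. Substituting $y_N=be^{-t}$ in \eqref{eq:law}, the conditional
density of $t_x$ is proportional to $e^{-at-b\cosh t}$. \qed

\section{Proof of Theorem \ref{th2}}

We first fix some notation for the electrical network $c_{ij}$. For nonempty
$B\subset\Lambda$, let $v$ be the minimizer of $\cE(v,v)$ with $v=1$ on $B$ and
$v=0$ outside $\Lambda$. Then $r_B=1/\cE(v,v)$ is the resistance from $B$ to the
exterior, and $\nu^B=r_BAv$ is a probability measure on $B$. We write
$R_i=r_{\{i\}}=(A^{-1})_{ii}$, with $R_i=0$ outside $\Lambda$. If $\theta$ is a
unit flow from $B$ to infinity in $\Z^d$, Thomson's principle \cite{LP} gives
\begin{equation}\label{eq:thomson}
r_B\le\sum_{(ij)}\frac{\theta_{ij}^2}{c_{ij}}
\le\frac1\beta\sum_{(ij)}\theta_{ij}^2\,\frac{X_i^2+X_j^2}2 .
\end{equation}
One can choose $\theta$ independent of $t$, with $\sum\theta_{ij}^2=g_d$ if $B$
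is a point and $\sum\theta_{ij}^2\le C\ell^{2-d}$ if $B$ is a cube of side
$\ell$.

\paragraph{Case 1: $n<1$.}
Here $a>0$, so Lemma~\ref{lem:sym} implies
\begin{equation}\label{eq:onesided}
\langle\cosh2t_x\rangle\le\langle X_x^2\rangle .
\end{equation}
Lemma~\ref{lem:ward} below, with $B=\{x\}$, gives
$\langle X_x^2\rangle=1+(3-n)\langle R_x\rangle$. By \eqref{eq:thomson}, the
finite number $M=\sup_{x\in\Z^d}\langle X_x^2\rangle$ satisfies
$M\le1+(3-n)g_dM/\beta$. This proves (i).

\paragraph{Case 2: $n\ge1$.}
By the matrix-tree theorem $\det D$ is a positive sum of exponentials of linear
functions, so $\ln\det D$ is convex. As $a\le0$, the Hessian of
$S-a\ln\det D$ is at least $\beta$ times the Dirichlet Laplacian on $\Lambda$.
With $\bar t=\langle t_x\rangle$, the exponential form of the Brascamp--Lieb
inequality \cite{BL,DGI} gives
\[
\langle e^{q(t_x-\bar t)}\rangle\le e^{q^2g_d/(2\beta)},\qquad q\in\R .
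\]
Lemma~\ref{lem:sym} shows that $\langle e^{2at_x}\rangle=1$, that $\bar t\ge0$,
and that $\bar t=0$ if $a=0$. Taking $q=2a$ we get $\bar t\le|a|g_d/\beta$.
Taking $q=\pm2$ then proves (ii). \qed

\subsection{The Ward identity}

Identities for a single site, derived from the hyperbolic symmetry, are basic
tools in \cite{SZ,DSZ}. We need a version for a set of sites. Its important
feature is that the single-site resistances appear only with the coefficient
$2a=1-n$.

\begin{lemma}\label{lem:ward}
For all real $a$ and all nonempty $B\subset\Lambda$,
\begin{equation}\label{eq:ward}
\Bigl\langle\sum_{i\in B}\nu^B_iX_i^2\Bigr\rangle
=1+2\langle r_B\rangle+2a\Bigl\langle\sum_{i\in B}\nu^B_iR_i\Bigr\rangle .
\end{equation}
\end{lemma}

\paragraph{Proof.}
We integrate by parts along the vector field $t\mapsto r_Bv$ on $\R^\Lambda$.
Write $\partial_i=\partial/\partial t_i$ and $g=A^{-1}$, extended by zero
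outside $\Lambda$. Then
\begin{equation}\label{eq:dlogdet}
\partial_i\ln\det D=\sum_{j\sim i}c_{ij}(g_{ii}+g_{jj}-2g_{ij})-2=-(AR)_i,
\end{equation}
because $\sum_{j\sim i}c_{ij}(g_{ii}-g_{ij})=1$. Moreover
$2\beta\sinh(t_j-t_i)=c_{ij}(X_i^2-X_j^2)$. So the density $\rho$ of $\mu$
satisfies $\nabla\ln\rho=\frac12A(X^2-1-2aR)$, and
\begin{equation}\label{eq:score}
r_Bv\cdot\nabla\ln\rho=\frac12\sum_{i\in B}\nu^B_i(X_i^2-1-2aR_i).
\end{equation}

Next we compute the divergence. Let $g'$ be the inverse of the restriction of
$A$ to $\Lambda\setminus B$, extended by zero, and $R'_i=g'_{ii}$.
Differentiating the equation $Av=0$ on $\Lambda\setminus B$ gives
\[
\partial_iv_i=-\sum_{j\sim i}c_{ij}(v_i-v_j)(g'_{ii}-g'_{ij}).
\]
In the sum over $i$ the terms $g'_{ij}$ cancel in pairs. Hence
${\rm div}\,v=-\cE(v,R')=0$, since $Av$ is supported on $B$, where $R'=0$.
As $v$ is a minimizer, only the conductances need to be differentiated in
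$\cE(v,v)$. Thus
\[
v\cdot\nabla\cE(v,v)=\sum_{(ij)}c_{ij}(v_i+v_j)(v_i-v_j)^2
=\cE(v,v^2)=\cE(v,v),
\]
where the last step uses $v^2=v$ on $B$. We conclude that
${\rm div}(r_Bv)=-r_B$. The average of \eqref{eq:score} therefore equals
$\langle r_B\rangle$, which is \eqref{eq:ward}. \qed

\section{Proof of Theorem \ref{th3}}

Let $\ell\ge2$ be an integer, to be fixed at the end. For $x\in\Z^d$ set
\[
B_x=x+\{0,\dots,\ell-1\}^d,\qquad Y_x=\min_{j\in B_x}X_j^2 .
\]
We shall bound $Y$ by $X^2$ with a gain of order $\ell^{-1}$, and $X^2$ by $Y$
with a loss of order $\ell^{1/2}$. The other parameters are
\begin{equation}\label{eq:param}
T=\ell^{d+2},\qquad\Gamma=T^{4d}e^{C_1/\beta},\qquad
\varepsilon=\frac1{T\Gamma^2},
\end{equation}
where $C_1=C_1(d)$ is large. We assume $0<a\le\varepsilon$. Then $2daT\le1$,
$d\ell\varepsilon\le1$ and $a\ell^d\le\ell^{-1}$. Since $\beta\le1$, constant
factors can be absorbed in $e^{C/\beta}$.

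Let $\omega_j$ be proportional to $e^{-\varepsilon|j|}$, with
$\sum_{j\in\Z^d}\omega_j=1$. For a nonnegative random field $f$ on $\Z^d$ define
\[
[f]=\sup_{z\in\Z^d}\sum_{x\in\Z^d}\omega_{x-z}\,\E f_x .
\]
This is subadditive and invariant under translations of $f$. The quantity to be
estimated is $U=[X^2]$. It is finite, and $U\ge1$ because $X=1$ outside
$\Lambda$.

\paragraph{Step 1.}
If $B_x\not\subset\Lambda$, then $Y_x\le1$. Otherwise Lemma~\ref{lem:ward} gives
\[
\langle Y_x\rangle\le1+2\langle r_{B_x}\rangle
+2a\sum_{i\in B_x}\langle R_i\rangle .
\]
We apply \eqref{eq:thomson} with the translates of one flow from a cube and one
flow from a point. The result is
\begin{equation}\label{eq:Y}
[Y]\le1+\frac{C}{\beta}\bigl(\ell^{2-d}+a\ell^d\bigr)U\le1+\frac{CU}{\beta\ell}.
\end{equation}

\paragraph{Step 2.}
For the reverse bound we couple the model with the one at $n=1$, by driving two
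Langevin equations with the same noise as in \cite{FS}:
\begin{align}
dt_i&=\Bigl[\beta\sum_{j\sim i}\sinh(t_j-t_i)+\sigma_i\Bigr]d\tau
+\sqrt2\,d{\sf B}_i,&t(0)&\sim\mu,\\
d\phi_i&=\beta\sum_{j\sim i}\sinh(\phi_j-\phi_i)\,d\tau+\sqrt2\,d{\sf B}_i,
&\phi(0)&=0.
\end{align}
Here $i\in\Lambda$, both fields vanish outside $\Lambda$, and
$\sigma_i=a\,\partial_i\ln\det D$. The ${\sf B}_i$ are independent Brownian
motions, independent of $t(0)$. Each term of the sum in \eqref{eq:dlogdet} is a
conductance times the effective resistance across the same edge, so it lies in
$[0,1]$. Hence
\[
|\sigma_i|\le2da .
\]
Both drifts are smooth and differ by a bounded term from $-\nabla S$, with $S$
convex. So the equations have global solutions for every continuous driving
path. The first is the gradient diffusion of $\mu$, and $t(\tau)$ has law $\mu$
for all $\tau$.

The difference $w=t-\phi$ is $C^1$ in time, and
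\begin{equation}\label{eq:w}
\dot w_i=-\sum_{j\sim i}k_{ij}(w_i-w_j)+\sigma_i,\qquad w(0)=t(0),
\end{equation}
where $k_{ij}=k_{ji}\ge\beta$ and
$k_{ij}(w_i-w_j)=\beta[\sinh(t_i-t_j)-\sinh(\phi_i-\phi_j)]$.

We use two estimates, proved in Lemmas~\ref{lem:phi} and~\ref{lem:barrier}. The
first is
\begin{equation}\label{eq:gauss}
\E\,e^{q\phi_x(\tau)}\le e^{Cq^2/\beta},\qquad q\in\R,\ \tau\ge0 .
\end{equation}
The second says that $e^{-2w}$ cannot be concentrated on very unlikely
realizations of the noise. Let $\pi_j$ be the probability on $\Z^d$ proportional
to $(1+|j|)^{-2d}$, and set
\[
N_x=\frac12\Bigl(1+\sum_j\pi_{j-x}X_j^2(0)\Bigr),\qquad\text{so that }[N]\le U .
\]
For every nonnegative function $\zeta$ of the Brownian motions,
\begin{equation}\label{eq:ui}
\E\bigl[\zeta\,e^{-2w_x(\tau)}\bigr]\le\Gamma\,(\E\zeta^2)^{1/2}\,\E N_x,
\qquad0\le\tau\le T .
\end{equation}
We also set $F_i=\sum_{j\sim i}e^{|\phi_i-\phi_j|}\ge2d$. By \eqref{eq:gauss},
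we have $6(\E F_i^2)^{1/2}\le\Gamma$ if $C_1$ is large.

\paragraph{Step 3.}
We show that $h=(e^{-w}-1)_+$ varies slowly at some time $\tau\le T$. Fix $z$
and write $\omega_i$ for $\omega_{i-z}$. Let $\Phi(w)=(e^{-w}-1)_+^2$ and
\[
H=\sum_i\omega_i\Phi(w_i),\qquad
\cD=\sum_{(ij)}\min(\omega_i,\omega_j)\,(h_i-h_j)^2 .
\]
Put $\Phi'_i=\Phi'(w_i)$, which vanishes outside $\Lambda$. Label the ends of
each pair so that $w_i\le w_j$. By \eqref{eq:w},
\[
\dot H=-\sum_{(ij)}k_{ij}(w_i-w_j)
\bigl[\omega_i(\Phi'_i-\Phi'_j)+(\omega_i-\omega_j)\Phi'_j\bigr]
+\sum_{i\in\Lambda}\omega_i\sigma_i\Phi'_i .
\]
Since $\Phi''\ge2(dh/dw)^2$, the Cauchy--Schwarz inequality gives
$(w_i-w_j)(\Phi_i'-\Phi'_j)\ge2(h_i-h_j)^2$. For the remaining terms we use
\[
|\omega_i-\omega_j|\le2\varepsilon\omega_i,\qquad
|\Phi'(w)|\le2e^{-2w},\qquad
k_{ij}|w_i-w_j|\le e^{|\phi_i-\phi_j|}\,e^{w_j-w_i},
\]
together with $e^{-w_i-w_j}\le e^{-2w_i}$ and $|\sigma_i|\le\varepsilon F_i$.
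This gives
\begin{equation}
\dot H\le-2\beta\cD+6\varepsilon\sum_i\omega_iF_ie^{-2w_i}.
\end{equation}
By \eqref{eq:ui} the last term has expectation at most
$\varepsilon\Gamma^2U=U/T$. Also $H\ge0$ and $\E H(0)\le U$. Integrating, we find
$\beta\int_0^T\E\cD\,d\tau\le U$. So there is a deterministic $\tau\in[0,T]$ with
\begin{equation}\label{eq:D}
\E\cD(\tau)\le\frac{U}{\beta T}.
\end{equation}

\paragraph{Step 4.}
All fields are now taken at this time $\tau$. Let $G_x$ be the event that
$|\phi_j|\le\frac18\ln\ell$ for all $j\in B_x$. On $G_x$ we have
\[
X_x\le\ell^{1/8}(1+h_x),\qquad h_j\le\ell^{1/8}X_j\quad(j\in B_x).
\]
Join $x$ to a site where the minimum $Y_x$ is attained, by a self-avoiding path in $B_x$ of at
most $d\ell$ steps. Summing the increments of $h$ along it, we obtain
\begin{equation}\label{eq:good}
X_x^2{\bf 1}_{G_x}\le3\ell^{1/4}\Bigl[1+\ell^{1/4}Y_x
+d\ell\sum_{(ij)\subset B_x}(h_i-h_j)^2\Bigr].
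\end{equation}
Each pair lies in at most $\ell^d$ cubes, and $\omega_x\le3\omega_j$ for
$j\in B_x$. Therefore
\begin{equation}\label{eq:cubes}
\sum_x\omega_x\sum_{(ij)\subset B_x}(h_i-h_j)^2\le3\ell^d\cD .
\end{equation}
By \eqref{eq:gauss}, $\mathbb{P}(G_x^c)\le2\ell^de^{-c\beta(\ln\ell)^2}$. We apply
\eqref{eq:ui} to $\zeta=e^{-2\phi_x}{\bf 1}_{G_x^c}$ and get
\begin{equation}\label{eq:bad}
\E\bigl[X_x^2{\bf 1}_{G^c_x}\bigr]
\le\Gamma\bigl(\E e^{-8\phi_x}\,\mathbb{P}(G_x^c)\bigr)^{1/4}\,\E N_x
\le\ell^Ce^{C/\beta-c\beta(\ln\ell)^2}\,\E N_x .
\end{equation}

Now sum \eqref{eq:good} and \eqref{eq:bad} against $\omega_x$. Since $t(\tau)$
has law $\mu$, we may insert \eqref{eq:Y}, as well as \eqref{eq:D} and
\eqref{eq:cubes}. The resulting bound does not depend on $z$, so
\begin{equation}
U\le6\sqrt\ell+\Bigl[\frac{C}{\beta\sqrt\ell}+\frac{C}{\beta\ell^{3/4}}
+\ell^Ce^{C/\beta-c\beta(\ln\ell)^2}\Bigr]U .
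\end{equation}
Choose $\ell=\lceil e^{C_2/\beta}\rceil$. If $C_2=C_2(d)$ is large, the bracket
is at most $\frac12$ for all $\beta\le1$. As $U$ is finite,
$U\le12\sqrt\ell$. The weight at the center is at least $c\varepsilon^d$, so
\[
\langle X_x^2\rangle\le C\varepsilon^{-d}\sqrt\ell\qquad\text{for all }x .
\]
By \eqref{eq:param}, $\varepsilon\ge e^{-C/\beta}$. Hence for large $C_0$ the
hypothesis of the theorem implies $a\le\varepsilon$, and the right side is at
most $e^{C_0/\beta}$. The theorem follows from \eqref{eq:onesided}. \qed

\subsection{The lemmas}

The first lemma uses Nash's argument for time dependent conductances, which is
familiar in the study of gradient fields \cite{NS}.

\begin{lemma}\label{lem:phi}
For $d\ge3$ the bound \eqref{eq:gauss} holds, uniformly in $\Lambda$, $x$ and
$\tau$.
\end{lemma}

\paragraph{Proof.}
Let $x\in\Lambda$. Replace ${\sf B}$ by ${\sf B}+f$, where $f(0)=0$ and $\dot f$
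is square integrable. The resulting change $u$ of $\phi$ solves
$\dot u=-{\cal L}u+\sqrt2\dot f$, $u(0)=0$. Here ${\cal L}$ is a Dirichlet
Laplacian on $\Lambda$ with time dependent conductances, all at least $\beta$.
Thus
\[
u_x(\tau)=\sqrt2\int_0^\tau\bigl(P(s),\dot f(\tau-s)\bigr)\,ds,\qquad
P'(s)=-{\cal L}(\tau-s)P(s),\quad P(0)={\bf 1}_x .
\]
We have $P\ge0$ and $\|P\|_1\le1$. Nash's inequality on $\Z^d$,
$\|P\|_2^{2+4/d}\le C\|\nabla P\|_2^2\|P\|_1^{4/d}$, gives
\[
\frac{d}{ds}\|P\|_2^2\le-2\beta\|\nabla P\|_2^2\le-c\beta\|P\|_2^{2+4/d},
\]
and so $\|P(s)\|_2^2\le(1+c\beta s)^{-d/2}$. This is integrable for $d\ge3$.
Hence
\[
u_x(\tau)^2\le\frac C\beta\int_0^\tau\|\dot f\|_2^2\,ds .
\]
A Wiener functional $J$ with Lipschitz constant $L$ under such shifts satisfies
$\E e^{q(J-\E J)}\le e^{q^2L^2/2}$, by Gaussian concentration \cite{L}. Finally
$\E\phi_x(\tau)=0$, because $\phi$ is an odd function of the noise. \qed

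\begin{lemma}\label{lem:barrier}
If $\beta\le1$, $2daT\le1$ and $C_1$ is large enough, then \eqref{eq:ui} holds
for all $x\in\Z^d$.
\end{lemma}

\paragraph{Proof.}
We use the maximum principle with a barrier whose width $Q$ depends only on the
noise. Define
\[
\sqrt Q=3d\int_0^T\sup_{i\in\Z^d}\frac{F_i(\tau)}{(1+|i-x|)^{1/2}}\,d\tau .
\]
Then $Q\ge d$. We use Jensen's inequality, bound the supremum by a sum, and
apply \eqref{eq:gauss}. This gives
\begin{equation}\label{eq:Q}
\E Q^{4d}\le CT^{8d}\sup_\tau\sum_i\frac{\E F_i(\tau)^{8d}}{(1+|i-x|)^{4d}}
\le T^{8d}e^{C/\beta}.
\end{equation}
Let $V_i=d\ln(1+|i-x|/Q)$ and
\[
M(\tau)=\max\Bigl\{0,\ \max_{i\in\Lambda}\bigl(-w_i(\tau)-V_i\bigr)\Bigr\}.
\]
This function is Lipschitz on $[0,T]$, and $-w_j-V_j\le M$ for all $j\in\Z^d$.
At almost every time with $M>0$ we have $\dot M=-\dot w_i$, where $i\in\Lambda$
attains the maximum. For such $i$ and all $j\sim i$,
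\[
w_j-w_i\ge V_i-V_j\ge-\delta,\qquad\delta:=\frac d{Q+|i-x|}\le1 .
\]
Now $\sinh(u-\delta)-\sinh u\ge-3\delta e^{|u|}$ and
$Q+|i-x|\ge Q^{1/2}(1+|i-x|)^{1/2}$. So \eqref{eq:w} implies
\[
\dot M\le3\delta F_i+2da\le\frac{3d}{\sqrt Q}\,
\frac{F_i}{(1+|i-x|)^{1/2}}+2da .
\]
By the definition of $Q$, it follows that $M(\tau)\le M(0)+2$ for $\tau\le T$.
Since $V_x=0$ and $w(0)=t(0)$,
\[
e^{-2w_x(\tau)}\le e^{4}\Bigl(1+\sum_{i\in\Lambda}
\frac{X_i^2(0)}{(1+|i-x|/Q)^{2d}}\Bigr)\le CQ^{2d}N_x .
\]
The variable $N_x$ is independent of $(Q,\zeta)$. Multiply by $\zeta$, take
expectations, and use the Cauchy--Schwarz inequality and \eqref{eq:Q}. \qed

\end{document}
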